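\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\alg}{\mathsf{ALG}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\dr}{\,\mathrm{d}r}
\newcommand{\ba}{\mathbf{a}}

\title{The Optimal Competitive Ratio of Fractional Fully Online Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Huang et al.~(SODA 2019) proved that the water-filling algorithm is exactly $(2-\sqrt2)$-competitive for fractional fully online matching. Later work gave a $0.6$-competitive algorithm and showed that no algorithm beats $0.6132$.

This paper closes the gap. The optimal competitive ratio, on general graphs and on bipartite graphs alike, is the value $\Gamma^*$ of an explicit variational problem over one monotone function of one variable, and $0.605\le\Gamma^*<0.607$. The hardness result also covers randomized integral algorithms. The optimal algorithm comes from a minimax argument, and we do not claim that it is efficient.
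\end{abstract}

\section{Introduction}

In the online bipartite matching problem of Karp, Vazirani and Vazirani~\cite{KVV}, one side of the graph is known in advance, and the optimal competitive ratio is $1-1/e$. The \textsf{Fully Online Matching} problem of Huang et al.~\cite{HKTWZZ} removes this assumption. Every vertex of a general graph has an arrival and a deadline, and an edge can be used only while both endpoints are present. The model describes markets such as ride-sharing, in which all participants come and go.

For the fractional problem, Huang, Peng, Tang, Tao, Wu and Zhang~\cite{HPTTWZ} showed that \textsf{Water-Filling} has competitive ratio exactly $2-\sqrt2\approx0.585$. That algorithm ignores the edges between vertices that are still waiting. Using these edges, Huang, Tang, Wu and Zhang~\cite{HTWZ20} obtained $0.592$, and Tang and Zhang~\cite{TZ} obtained $0.6$ (stated as $0.599$ in the recent combined version~\cite{HTWZ26}). The hardness bound went from $0.6317$~\cite{HKTWZZ} to $0.6297$~\cite{EKLS} and then to $0.6132$~\cite{TZ,HTWZ26}. The optimal ratio remained open.

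\subsection{Our Contributions and Techniques}

We determine the optimal ratio. It is the following constant.

\begin{definition}[Profile]\label{def:profile}
Fix $\Gamma\in(0,1)$ and let $c=1-\Gamma$. A \emph{profile} for $\Gamma$ is a non-decreasing, right-continuous function $\rho:[0,\Gamma]\to(0,1]$ with $\rho(r)\le r+c$. Put
\[
d(q)=\int_0^\Gamma\Big(1-\frac{1-q}{\rho(r)}\Big)^+\dr .
\]
For $\tau\in[0,1]$ and $r\in(0,\Gamma)$, let $U_r(\tau)=1$ if $r\le d(\tau)$ or $\rho(r)\le\tau$. Otherwise let
\begin{equation}\label{eq:U}
U_r(\tau)=\max_{0\le b\le\tau}\left\{1-\frac{r-d(\tau)}{r-d(b)}\Big(1-\frac{b}{\rho(r)}\Big)\right\}.
\end{equation}
The profile is \emph{feasible} if $W(\tau):=\int_0^\Gamma U_r(\tau)\dr\le\tau$ for all $\tau\in[0,1]$. Let $\Gamma^*$ be the supremum of all $\Gamma$ that have a feasible profile.
\end{definition}

\begin{theorem}\label{thm:main}
There is a deterministic $\Gamma^*$-competitive algorithm for fractional fully online matching on general graphs. No algorithm, fractional or randomized integral, has a larger competitive ratio, even on bipartite graphs. Moreover, $0.605\le\Gamma^*<0.607$.
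\end{theorem}

\paragraph{Competitive Analysis.}
By the minimax theorem, we may assume that the instance comes from a known distribution. The dual of the best online policy then gives every vertex a \emph{price}. Prices are martingales, and the prices of two adjacent vertices sum to at least $1$ while both are present. We let each vertex start with wealth equal to its price and place fair bets. If the final wealth of the two endpoints of every edge sums to at least $\Gamma$, the ratio $\Gamma$ follows.

A vertex bets so as to keep its wealth above a rising floor, as in the martingales of Az\'ema and Yor~\cite{AY} and their use in portfolio insurance~\cite{EM}. Read in this language, the history-based pricing of~\cite{TZ} uses only the initial, maximum and final price of a vertex. The main new ingredient is a comparison lemma. It lets a vertex bound the floors of all its earlier neighbors by simulating one imaginary neighbor. The quantity $W(\tau)$ is the cost, at initial price $\tau$, of insuring against that neighbor.

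\paragraph{Matching Hardness.}
We show that the adversary can drive all prices by one random walk, with price $q$ on one side of a bipartite graph and $1-q$ on the other. A product construction converts any $\Gamma$-competitive algorithm into betting strategies against this walk. In the Brownian limit, the least wealth with which a vertex can survive defines a profile, and no strategy pays less than $W(\tau)$. A quantitative estimate handles the large initial prices.

\paragraph{What Remains Open.}
We have no closed form for $\Gamma^*$. For instances with at most $n$ vertices our algorithm is the solution of a finite but very large linear program, and for unknown $n$ it is obtained by compactness. Finding an efficient optimal algorithm is open. We do not improve the known integral algorithms.

\subsection{Other Related Works}

For integral matching on bipartite graphs, \textsf{Ranking} has ratio $0.567$~\cite{HPTTWZ} and the best known ratio is $0.569$~\cite{HTWZ20}. On general graphs it is $0.539$~\cite{DY}. If edges must be decided when their later endpoint arrives, the fractional ratio $0.526$ of Wang and Wong~\cite{WW} was recently proved optimal by Tang~\cite{Tang}. Like Tang, we extract a certificate from a concave value function of the adversary's game. Under edge arrivals the optimal ratio is $1/2$~\cite{GKMSW}.

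Kesselheim, Molinaro, Patton and Singla~\cite{KMPS} also combine minimax with martingale inequalities to obtain online algorithms. Their martingale is the posterior of the offline optimum, whereas ours is the dual of the online optimum. Our product construction is in the spirit of the gadget-based lower bounds for streaming matching~\cite{Kap,AJX}.

\section{Preliminaries}

\paragraph{Fractional Matching.}
An instance is a sequence of steps, each the arrival or the deadline of a vertex. An arrival reveals the edges to earlier vertices, and all neighbors of a vertex arrive before its deadline. A vertex is \emph{present} from its arrival step to its deadline step, inclusive. At each step the algorithm may increase $x_{uv}$ for edges whose endpoints are both present, subject to $\sum_v x_{uv}\le1$ for every $u$. It is $\Gamma$-competitive if $\alg=\sum x_{uv}\ge\Gamma\cdot\opt$ on every instance, where $\opt$ is the size of a maximum matching.

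Postponing each increase to the earlier deadline of the edge changes nothing, so this is the model of~\cite{HPTTWZ}. Taking expectations turns a randomized algorithm into a deterministic fractional one.

\paragraph{Profiles.}
Fix a profile $\rho$. For $a\in[0,\Gamma]$ and $p,q\in[0,1]$, define
\begin{gather*}
S(a)=\int_a^\Gamma\frac{\mathrm{d}r}{\rho(r)},\qquad L_a(p)=a+pS(a),\qquad \ell_a(q)=\Gamma-L_a(1-q),\\
F_a(p)=a+\int_a^\Gamma\min\Big\{1,\frac p{\rho(r)}\Big\}\dr,\qquad F=F_0 .
\end{gather*}
Let $h(p)$ be the length of the interval $\{r:\rho(r)\le p\}$. In the language of \textsf{Water-Filling}, a vertex with dual value $a$ has unmatched portion $S(a)$ and keeps a share $\rho(a)$ of any new match. The following facts are immediate.
\begin{enumerate}
\item[(F1)] $L_a(p)$ is non-increasing in $a$ up to $h(p)$ and non-decreasing afterwards, and $F_a(p)=L_{\max\{a,h(p)\}}(p)$. The function $F_a(p)$ is concave in $p$, non-decreasing in $a$ and in $p$, and lies in $[a,\Gamma]$.
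\item[(F2)] $d(q)=\Gamma-F(1-q)$ is convex and non-decreasing, with $d(0)=0$. The line $\ell_a$ has slope $S(a)$, lies below $d$, and touches $d$ at $1-\rho(a)$.
\item[(F3)] If $h(p)\le a<\Gamma$, then $\rho(a)\ge p$.
\item[(F4)] $U_r(\tau)$ is non-decreasing in $\tau$ and is at least $\min\{1,\tau/\rho(r)\}$. In particular $W\ge F$.
\end{enumerate}

\section{Tight Competitive Ratio of the Fractional Problem}

\subsection{Lower Bound on the Competitive Ratio}

Consider a finitely supported distribution over instances. We name vertices by their order of arrival, and martingales are taken with respect to the history of the instance. A \emph{price system} gives each vertex $v$, from its arrival on, a $[0,1]$-valued martingale $\pi_v(t)$ such that $\pi_u(t)+\pi_v(t)\ge1$ whenever $u$ and $v$ are adjacent and both present. Let $\tau_v$ be the price of $v$ at its arrival.

\begin{lemma}\label{lem:minimax}
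If $\E\sum_v\tau_v\ge\Gamma\cdot\E\opt$ for every distribution and every price system, then a deterministic $\Gamma$-competitive algorithm exists.
\end{lemma}

\begin{proof}
Fix $n$ and a distribution $\mu$ with full support on the $n$-vertex instances. Maximizing $\E\alg$ is a linear program. It has a variable for each history and each edge whose endpoints are then present, and a capacity constraint for each instance $\omega$ and vertex $v$. Write the optimal dual variables as $\mu(\omega)\xi_v(\omega)$. The optimum equals $\E\sum_v\xi_v$, and dual feasibility says that $\E[\xi_u+\xi_v\mid\text{history}]\ge1$ whenever $u,v$ are adjacent and present.

The truncations $\min\{1,\E[\xi_v\mid\text{history}]\}$ are supermartingales with the same covering property. We raise them to martingales, going forward in time from the arrival of $v$. Given the value at step $t$, move all truncated values at step $t+1$ towards $1$ by a common fraction, until their mean equals it. The result is a price system with $\E\tau_v\le\E\xi_v$. Hence some algorithm has $\E\alg\ge\Gamma\cdot\E\opt$.

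By continuity the same holds for every $\mu$. By the minimax theorem, one algorithm is $\Gamma$-competitive on all $n$-vertex instances, and also on smaller ones, which can be padded with isolated vertices at the end. An algorithm is a point in a countable product of unit intervals. The points that are feasible and $\Gamma$-competitive on instances with at most $n$ vertices form a decreasing sequence of non-empty compact sets, so they have a common point.
\end{proof}

\begin{theorem}\label{thm:lower}
If $\Gamma$ has a feasible profile, then $\E\sum_v\tau_v\ge\Gamma\cdot\E\opt$ for every price system.
\end{theorem}

Fix a feasible profile and a price system. We write $\E_t$ for expectation given the history up to step $t$.

\paragraph{Floor Updates.}
Let $p_t$ be a $[0,1]$-valued martingale, and suppose that the current \emph{floor} satisfies $a_t\ge h(p_t)$. Let $\bar a$ be the largest $b\in[a_t,\Gamma]$ with
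\[
\E_tF_b(p_{t+1})\le L_{a_t}(p_t).
\]
The \emph{update} of $a_t$ is $a'=\max\{\bar a,h(p_{t+1})\}$. The choice $b=a_t$ satisfies the inequality because $F_b\le L_b$. Since $F_\Gamma\equiv\Gamma\ge L_{a_t}(p_t)$, continuity gives equality at $\bar a$. By (F1),
\begin{equation}\label{eq:fair}
L_{a'}(p_{t+1})=F_{\bar a}(p_{t+1})\qquad\text{and}\qquad\E_tL_{a'}(p_{t+1})=L_{a_t}(p_t).
\end{equation}

\begin{lemma}[Comparison]\label{lem:compare}
Let $a_t\ge e_t$ be floors for the martingales $p_t$ and $\tilde p_t$. If $p_{t+1}\ge\tilde p_{t+1}$ in every outcome, then their updates satisfy $a'\ge e'$.
\end{lemma}

\begin{proof}
It suffices to show $\bar a\ge\bar e$, and we may assume $\bar e>a_t$. The slopes of $F_{\bar e}$ are at most $S(a_t)$, so $F_{\bar e}-L_{a_t}$ is non-increasing. Therefore
\[
\E_tF_{\bar e}(p_{t+1})-L_{a_t}(p_t)\le\E_tF_{\bar e}(\tilde p_{t+1})-L_{a_t}(\tilde p_t)=L_{e_t}(\tilde p_t)-L_{a_t}(\tilde p_t)\le0 .
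\]
The last step uses (F1) and $h(\tilde p_t)\le e_t\le a_t$.
\end{proof}

\paragraph{The Imaginary Neighbor.}
Fix a vertex $v$. Count time from its arrival, and write $\pi_t$ for its price and $\tau=\pi_0$. Let $e_0=h(1-\tau)$, and obtain $e_t$ by successive updates for the martingale $1-\pi_t$. Think of $e_t$ as the floor of a neighbor whose price is as low as the constraints allow. That neighbor is short of $\Gamma$ by $\ell_{e_t}(\pi_t)$, which is a martingale by~\eqref{eq:fair}. Vertex $v$ must be able to cover every value that this shortfall takes. We price the obligation one layer $r\in(0,\Gamma)$ at a time.

Let $k_r$ be the largest $e$ with $\ell_e(\rho(r))\ge r$, or $0$ if there is none. Since $\ell_\Gamma\equiv0$, we have $\ell_e(\rho(r))\le r$ for $e\ge k_r$, with equality at $e=k_r$ if $k_r>0$. Abbreviating $\rho=\rho(r)$, define $\psi_r(p,e)=p/\rho$ for $e\ge k_r$, and
\begin{equation}\label{eq:psi}
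\psi_r(p,e)=\frac p\rho+\frac{\ell_e(p)-\ell_{k_r}(p)}{\rho\,S(k_r)}=1-\frac{r-\ell_e(p)}{\rho\,S(k_r)}\qquad\text{for }e<k_r .
\end{equation}
In both cases $\psi_r$ is affine and increasing in $p$. Let $a^*(p,e)=\max\{h(p),\ell_e(p)\}$.

\begin{lemma}\label{lem:layers}
If $e\ge h(1-p)$, then:
\begin{enumerate}
\item[(a)] $\psi_r(p,e)\ge p/\rho(r)$;
\item[(b)] $\psi_r(p,e)\ge1$ for $r<a^*(p,e)$, and $\psi_r(p,e)\le1$ for $r>a^*(p,e)$;
\item[(c)] $\min\{1,\psi_r(p,e)\}\le U_r(p)$.
\end{enumerate}
Moreover, $\psi_r(\pi_t,e_t)$ is a supermartingale.
\end{lemma}

\begin{proof}
Part (a) holds because $\ell_e(p)\ge\ell_{k_r}(p)$ for $h(1-p)\le e<k_r$, by (F1).

For (b), the case $r<h(p)$ follows from (a). Suppose $r<\ell_e(p)$. If $e<k_r$, use~\eqref{eq:psi}. If $e\ge k_r$, then $\ell_e(\rho)\le r<\ell_e(p)$, so $p>\rho$. For $r>a^*(p,e)$, both formulas for $\psi_r$ are at most $1$.

For (c), by (F4) we may assume $e<k_r$, $r>d(p)$ and $\rho>p$. Take $b=1-\rho(k_r)$. By (F3), $b\le1-\rho(e)\le p$. By (F2), $r-d(b)=S(k_r)(\rho-b)$ and $\ell_e(p)\le d(p)$. So~\eqref{eq:psi} is at most the term of~\eqref{eq:U} indexed by $b$.

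Finally, consider the update at step $t$. If $\bar e\ge k_r$, the next value of $\psi_r$ is $\pi_{t+1}/\rho$, and (a) applies. If $\bar e<k_r$, then in every outcome
\[
\ell_{e_{t+1}}(\pi_{t+1})=\Gamma-F_{\bar e}(1-\pi_{t+1})\ge\ell_{k_r}(\pi_{t+1}).
\]
Thus the next value is at most the expression~\eqref{eq:psi}, even if $e_{t+1}\ge k_r$. That expression has conditional mean $\psi_r(\pi_t,e_t)$.
\end{proof}

Define
\[
\Phi(p,a,e)=a+\int_a^\Gamma\psi_r(p,e)\dr=L_a(p)+\int_a^\Gamma\Big(\psi_r(p,e)-\frac p{\rho(r)}\Big)\dr .
\]
Suppose $e\ge h(1-p)$. By Lemma~\ref{lem:layers}, $\Phi$ is non-increasing in $a$ up to $a^*(p,e)$ and non-decreasing afterwards, and
\begin{equation}\label{eq:minPhi}
\min_a\Phi(p,a,e)=\int_0^\Gamma\min\{1,\psi_r(p,e)\}\dr\le W(p)\le p .
\end{equation}

\begin{lemma}\label{lem:start}
There is $a_0\ge a^*(\tau,e_0)$ such that the affine function $\Phi(\cdot,a_0,e_0)$ has slope at most $1$ and $\Phi(\tau,a_0,e_0)\le\tau$.
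\end{lemma}

\begin{proof}
If $k_r>0$, then $\rho(r)S(k_r)\ge r$, because $\ell_{k_r}(0)\le0$. So the slope of $\Phi(\cdot,a,e_0)$ is finite for $a>0$. It is continuous and non-increasing in $a$, possibly infinite at $a=0$, and it vanishes at $a=\Gamma$. Let $a_0$ be the smallest $a\ge a^*(\tau,e_0)$ at which it is at most $1$. If $a_0=a^*(\tau,e_0)$, we are done by~\eqref{eq:minPhi}.

Otherwise the slope at $a_0$ is exactly $1$. Let $\hat p=\inf\{p\ge\tau:a^*(p,e_0)\ge a_0\}$, which is well defined since $h(1)=\Gamma$. We have $e_0\ge h(1-p)$ for all $p\ge\tau$. By Lemma~\ref{lem:layers}(b) and continuity in $p$, the value $\psi_r(\hat p,e_0)$ is at least $1$ for $r<a_0$ and at most $1$ for $r>a_0$. Hence~\eqref{eq:minPhi} gives $\Phi(\hat p,a_0,e_0)\le\hat p$. As the slope is $1$, also $\Phi(\tau,a_0,e_0)\le\tau$.
\end{proof}

\paragraph{Wealth.}
The floor of $v$ starts at $a_0$. At each step, let $a'$ be the update of $a_t$ for the martingale $\pi_t$, and set $a_{t+1}=\max\{a',a^*(\pi_{t+1},e_{t+1})\}$. The wealth of $v$ is
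\[
X_t=\Phi(\pi_t,a_t,e_t)+\tau-\Phi(\tau,a_0,e_0).
\]

\begin{lemma}\label{lem:wealth}
$X_t$ is a supermartingale with $X_0=\tau$. At all times,
\[
X_t\ge L_{a_t}(\pi_t)\ge a_t\ge\ell_{e_t}(\pi_t)\qquad\text{and}\qquad X_t\ge\Gamma-e_t .
\]
\end{lemma}

\begin{proof}
Use the second expression for $\Phi$. By~\eqref{eq:fair}, Lemma~\ref{lem:layers} and $a'\ge a_t$, we have $\E_t\Phi(\pi_{t+1},a',e_{t+1})\le\Phi(\pi_t,a_t,e_t)$. Raising $a'$ to $a^*$ does not increase $\Phi$. So $X_t$ is a supermartingale. The first chain of inequalities follows from Lemmas~\ref{lem:layers}(a) and~\ref{lem:start} and the definition of $a_t$.

For the last inequality, assume $e_t<\Gamma$ and let $m=1-\rho(e_t)$. Then $m\ge\Gamma-e_t$, because $\rho(r)\le r+c$. Also $m\le\min\{\pi_t,\tau\}$, by (F3). The value $\ell_e(m)$ is non-decreasing in $e\in[0,e_t]$. Checking the three cases $k_r\le e_0$, $e_0<k_r\le e_t$ and $e_t<k_r$ gives $\psi_r(m,e_t)\ge\psi_r(m,e_0)$. Further, $\psi_r(m,e_0)\le\psi_r(\tau,e_0)\le1$ for $r>a_0$. Hence
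\[
\Phi(\pi_t,a_t,e_t)\ge\Phi(m,a_t,e_t)\ge\Phi(m,a_t,e_0)\ge\Phi(m,a_0,e_0)\ge\Phi(\tau,a_0,e_0)-(\tau-m),
\]
where the last step uses the slope bound of Lemma~\ref{lem:start}. Thus $X_t\ge m\ge\Gamma-e_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\alpha_v\ge0$ be the wealth of $v$ at its deadline. Then $\E\alpha_v\le\E\tau_v$, so it suffices to show $\alpha_u+\alpha_v\ge\Gamma$ for every edge $(u,v)$. Let $u$ be the endpoint that arrives first. When $v$ arrives,
\[
a^u\ge h(\pi_u)\ge h(1-\pi_v)=e^v .
\]
By Lemma~\ref{lem:compare}, $a^u\ge e^v$ for as long as both are present. Evaluate all quantities at the earlier deadline and apply Lemma~\ref{lem:wealth}. If it is the deadline of $v$, then $\alpha_v\ge\Gamma-e^v$ and $\alpha_u\ge a^u\ge e^v$. If it is the deadline of $u$, then
\[
\alpha_u\ge F_{a^u}(\pi_u)\ge F_{e^v}(1-\pi_v)=\Gamma-\ell_{e^v}(\pi_v)\ge\Gamma-a^v\ge\Gamma-\alpha_v . \qedhere
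\]
\end{proof}

\subsection{Upper Bound on the Competitive Ratio}

\begin{theorem}\label{thm:upper}
Let $0.605\le\Gamma\le0.607$. If some algorithm is $\Gamma$-competitive on bipartite graphs, then $\Gamma<0.607$ and $\Gamma$ has a feasible profile.
\end{theorem}

Let $P=0.59$. Call a profile \emph{normal} if $0.605\le\Gamma\le0.607$ and $\rho(r)=r+c$ for all $r<P-c$. We use the following technical lemma, which is proved in Section~\ref{sec:normal}.

\begin{lemma}\label{lem:normal}
Let $\rho$ be a normal profile.
\begin{enumerate}
\item[(a)] If $\tau\le0.41$ and $r\ge P-c$, then $U_r(\tau)=\tau/\rho(r)$.
\item[(b)] If $W(\tau)\le\tau$ for all $\tau\le0.41$, then $\Gamma<0.607$ and $\rho$ is feasible.
\end{enumerate}
\end{lemma}

Fix an even integer $N$. Let $q_t$ be the simple random walk on $\{0,1/N,\dots,1\}$, started at $1/2$ and absorbed at the ends. A \emph{node} is a finite sequence of coin flips. There are two sides, with prices $q_t$ and $1-q_t$. An \emph{agent} is a side together with an arrival node.

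\begin{lemma}\label{lem:walk}
Suppose that some algorithm is $\Gamma$-competitive on bipartite graphs. Then every agent $v$ has a $[0,\Gamma]$-valued supermartingale $Y_v$, defined from its arrival on, such that:
\begin{enumerate}
\item[(a)] at its arrival, $Y_v$ is at most the price of $v$;
\item[(b)] on every path, if $u$ and $v$ are on opposite sides and both have arrived by time $\min\{t,t'\}$, then $Y_u(t)+Y_v(t')\ge\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness it suffices to treat a finite horizon. A \emph{type} $i$ is an agent together with a stopping time $\delta_i$, its deadline, between its arrival and the horizon. It exists on the paths through its arrival node. Let $\tau_i$ be its price at arrival on those paths, and $0$ elsewhere. Two types \emph{conflict} on a path if they exist, lie on opposite sides, and have intersecting lifetimes. Let $\mathcal F_t$ be the history of the walk.

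We claim that there are $\mathcal F_{\delta_i}$-measurable variables $X_i\ge0$, vanishing where $i$ does not exist, such that
\begin{equation}\label{eq:system}
\E X_i\le\E\tau_i\quad\text{for all }i,\qquad X_i+X_j\ge\Gamma\quad\text{whenever $i$ and $j$ conflict}.
\end{equation}
This implies the lemma. Let $x_v(\zeta)$ be the minimum of $\Gamma$ and of the values $X_i(\zeta)$ over the types $i$ of agent $v$ that stop at node $\zeta$. Let $Y_v(\zeta)$ be the largest conditional expectation of $x_v$ at a stopping time at or after $\zeta$. Then $Y_v$ is a supermartingale and $Y_v\ge x_v$. The two parts of~\eqref{eq:system} give (a) and (b).

Suppose that~\eqref{eq:system} has no solution. Farkas' lemma gives numbers $\lambda_i\ge0$ and random variables $z_{ij}=z_{ji}\ge0$, supported on the conflicts, with
\begin{equation}\label{eq:farkas}
\E\Big[\sum_jz_{ij}\Bigm|\mathcal F_{\delta_i}\Big]\le\lambda_i\qquad\text{and}\qquad\Gamma\cdot\E\sum_{\{i,j\}}z_{ij}>\sum_i\lambda_i\E\tau_i .
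\end{equation}
After scaling and rounding up, the $\lambda_i$ are positive integers. Replace type $i$ by $\lambda_i$ clones and divide $z$ evenly among them. We may thus assume $\lambda_i=1$ for all $i$ in a finite index set $I$. Taking conditional expectations, we may also assume that $z_{ij}$ is determined by time $\max\{\delta_i,\delta_j\}$. So $z$ is a fractional matching, but only in conditional expectation. The following instance makes it nearly feasible in every outcome.

\medskip\noindent\emph{Hard instance.}
For a large integer $K$, take a copy of the walk for each $\ba\in[K]^I$. There is an independent coin for each triple consisting of a time $t$, a set $J\subseteq I$ and a vector in $[K]^J$. To move from time $t$ to time $t+1$, copy $\ba$ uses the coin $(t,J,\ba|_J)$, where $J$ is the set of types whose deadline on the path of $\ba$ is at most $t$. Each copy is a random walk with the correct law. Copies that agree outside a set of coordinates follow the same path up to and including the first deadline of a type in that set.

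There is a vertex $(i,\ba)$ for each type $i$ that exists on the path of $\ba$. Round $t$ consists of all arrivals at time $t$, followed by all deadlines at time $t$. Join $(i,\ba)$ to $(j,\ba')$ if $\ba$ and $\ba'$ agree outside $\{i,j\}$ and the types $i,j$ conflict on the path of $\ba$. The two paths coincide until the earlier of the two deadlines. So the rule is symmetric, each edge is determined at the later arrival, and we obtain a valid bipartite instance. While both endpoints of an edge are present, their prices sum to $1$.

\medskip\noindent\emph{The algorithm.}
Let $\xi_w$ be the price of vertex $w$ at the horizon, in its own copy. Mass placed on an edge $(w,w')$ in round $t$ depends only on coins with time index less than $t$. Given these coins, $\xi_w+\xi_{w'}$ has mean $1$. By the capacity constraints,
\[
\E\alg=\E\sum_{(w,w')}x_{ww'}(\xi_w+\xi_{w'})\le\E\sum_w\xi_w=K^{|I|}\sum_i\E\tau_i .
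\]

\noindent\emph{The optimum.}
Order the types on each path by deadline, breaking ties by a fixed order. For each copy $\ba$ and each conflict on its path with $i$ before $j$, spread the weight $z_{ij}(\ba)$ evenly over the $K$ edges from $(j,\ba)$ to the vertices $(i,\ba')$ with $\ba'$ equal to $\ba$ outside coordinate $i$. The load on $(i,\ba)$ is then
\[
\sum_{j\text{ before }i}z_{ij}(\ba)+\frac1K\sum_{\ba'}\ \sum_{j\text{ after }i}z_{ij}(\ba').
\]
Condition on the path of $\ba$ up to $\delta_i$, which all $K$ copies $\ba'$ share. The first sum is now fixed. From then on the $K$ copies use disjoint sets of coins, so they are independent. By~\eqref{eq:farkas}, the load has conditional mean at most $1$ and variance $O(1/K)$, with a constant that does not depend on $K$. Removing the excess from overloaded vertices leaves a fractional matching of a bipartite graph. Hence
\[
\E\opt\ge K^{|I|}\Big(\E\sum_{\{i,j\}}z_{ij}-O(K^{-1/2})\Big).
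\]
For large $K$, \eqref{eq:farkas} gives $\E\alg<\Gamma\cdot\E\opt$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We extract a normal profile from Lemma~\ref{lem:walk} and show that it satisfies the hypothesis of Lemma~\ref{lem:normal}(b).

\medskip\noindent\emph{The profile.}
Suppose that agent $v$ has price $p$ at some time. Apply Lemma~\ref{lem:walk} to the opposite agent that arrives at that time. It gives
\begin{equation}\label{eq:floor}
Y_v\ge p-c\quad\text{from then on}.
\end{equation}
For a grid point $p$, let $G_N(p)$ be the infimum of $Y_v(\zeta)$ over all agents $v$ and all nodes $\zeta$ at which $v$ has price $p$. Interpolate linearly. The supermartingale property makes $G_N$ concave. Also $0\le G_N(p)\le\min\{p,\Gamma\}$, and $G_N(1)=\Gamma$ by~\eqref{eq:floor}. So $G_N$ is non-decreasing and $1$-Lipschitz. Along a subsequence of the factorials, $G_N$ converges uniformly to a concave function $G$.

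Run the price from $p$ until it hits $0$ or a given $\theta>p$. Optional stopping and~\eqref{eq:floor} give, in the limit,
\[
G(p)\ge\frac p\theta\,G(\theta)+\Big(1-\frac p\theta\Big)(p-c).
\]
Letting $\theta\downarrow p$ shows that the non-decreasing function $G(p)-pG'_+(p)$ is at least $p-c$. Define $H(p)=(p-c)^+$ for $p<P$, $H(p)=G(p)-pG'_+(p)$ for $P\le p<1$, and $H(1)=\Gamma$. Put $\rho(r)=\inf\{p:H(p)>r\}$ for $r<\Gamma$ and $\rho(\Gamma)=1$. This is a normal profile, and $h=H$ almost everywhere. On $[P,1]$, both $F(p)$ and $G(p)$ equal $p\big(\Gamma+\int_p^1H(\theta)\theta^{-2}\,\mathrm d\theta\big)$. In particular, $d(q)=\Gamma-G(1-q)$ for $q\le0.41$.

\medskip\noindent\emph{The Brownian limit.}
Fix a rational $\tau\in(0,0.41]$. For large $N$ in the subsequence, choose an agent $u$ and a node at which $u$ has price $1-\tau$ and $Y_u\le G_N(1-\tau)+1/N$. Let $v$ be the opposite agent arriving at that node.

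Let $B$ be a Brownian motion started at $\tau$ and stopped at the time $\sigma$ when it hits $0$ or $P$. Drive the price of $v$ by the successive moves of $B$ to a neighboring grid point. For rational $t\ge0$, let $t_N$ be the first time of this embedded walk that is at least $\min\{t,\sigma\}$. Let $D^N_t$ be the value of $\Gamma-Y_u$ at $t_N$, and let $Y^N$ be the value of $Y_v$ at $\sigma$. All these variables lie in $[0,\Gamma]$. Pass to a subsequence along which they converge weakly in $L^2$, to $D_t$ and $Y$.

Since $t_N\to\min\{t,\sigma\}$, the limit $D_t$ is adapted to the right-continuous, completed Brownian filtration. Optional stopping gives $\E[(D^N_t-D^N_s)\one_A]\ge0$ for $s<t$ and every event $A$ determined by time $s$, so $D$ is a submartingale. Linear inequalities survive weak limits. Hence the definition of $G_N$, Lemma~\ref{lem:walk} and~\eqref{eq:floor} give
\begin{gather*}
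D_0=d(\tau),\qquad D_t\le\Gamma-G(1-B_t),\qquad\E Y\le\tau,\\
Y\ge D_t,\qquad Y\ge\max_tB_t-c,\qquad Y\ge F(P)\ \text{ on }\{B_\sigma=P\}.
\end{gather*}
The right limits of $D$ form a bounded right-continuous submartingale with the same properties. By the Doob--Meyer decomposition it is a uniformly integrable martingale $M$ plus a non-decreasing process starting at $0$. Every martingale of the Brownian filtration has a continuous version (see~\cite{KS} for both facts). So $M$ is continuous, $M_0=d(\tau)$, and $M_t\le\min\{Y,\Gamma-G(1-B_t)\}$ for all $t$.

\medskip\noindent\emph{The cost of each layer.}
We claim that $\Pr[Y\ge r]\ge U_r(\tau)$ for $r<P-c$. Here $\rho=\rho(r)=r+c$. The claim is clear if $r\le d(\tau)$ or $\rho\le\tau$. Otherwise fix $b\le\tau$, and stop the martingale
\[
1-\frac{r-M_t}{r-d(b)}\Big(1-\frac b\rho\Big)
\]
when $M_t=r$, $B_t=\rho$ or $B_t=b$ first occurs. In the first two cases its value is at most $1$, and $Y\ge r$. In the third case $M_t\le d(b)$, so its value is at most $b/\rho$. This is the conditional probability that $B$ goes on to reach $\rho$, which forces $Y\ge r$. So $\Pr[Y\ge r]$ is at least the initial value of the martingale, which is the term of~\eqref{eq:U} indexed by $b$. This proves the claim.

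The event $B_\sigma=P$ has probability $\tau/P$, and $F(P)=P-c+P\,S(P-c)$. With Lemma~\ref{lem:normal}(a), we get
\[
\tau\ge\int_0^\Gamma\Pr[Y\ge r]\dr\ge\int_0^{P-c}U_r(\tau)\dr+\tau S(P-c)=W(\tau).
\]
Since $W$ is non-decreasing, the inequality extends to all $\tau\le0.41$. Lemma~\ref{lem:normal}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sec:example} gives a feasible profile for $0.605$, so $\Gamma^*\ge0.605$. The inequality of Theorem~\ref{thm:lower} passes to the supremum $\Gamma^*$, and Lemma~\ref{lem:minimax} yields a $\Gamma^*$-competitive algorithm. By Theorem~\ref{thm:upper}, no algorithm is $0.607$-competitive on bipartite graphs, so $\Gamma^*<0.607$. By the same theorem, every ratio in $[0.605,0.607)$ that is achievable on bipartite graphs has a feasible profile, and is therefore at most $\Gamma^*$.
\end{proof}

\section{Estimates for the Variational Problem}

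We begin with a bound that holds for every profile.

\begin{lemma}\label{lem:excess}
Let $s$ be the left derivative of $d$ at $\tau>0$. With the convention $1/0=\infty$,
\[
U_r(\tau)-\min\Big\{1,\frac\tau{\rho(r)}\Big\}\le\frac1{r+c}\Big(r+c-\tau-\frac{(r-d(\tau))^+}{s}\Big)^+ .
\]
\end{lemma}

\begin{proof}
The cases $\rho(r)\le\tau$ and $r\le d(\tau)$ follow from $\rho(r)\le r+c$. In the remaining case, the term of~\eqref{eq:U} indexed by $b$ is at most $\tau/\rho(r)$ if $d(b)=d(\tau)$. Otherwise it exceeds $\tau/\rho(r)$ by
\[
\frac{d(\tau)-d(b)}{r-d(b)}\left(1-\frac{\tau+(r-d(\tau))/s_b}{\rho(r)}\right),\qquad\text{where }s_b=\frac{d(\tau)-d(b)}{\tau-b}\le s .
\]
The first factor lies in $[0,1]$. The second can only grow when $s_b$ is replaced by $s$ and $\rho(r)$ by $r+c$.
\end{proof}

For a normal profile, let $y=1-S(0)$ and $g(p)=p-F(p)$. Let $\varphi(p)=p\ln(p/c)-p+c$ for $p\ge c$, and $\varphi(p)=0$ for $p\le c$. Since $F(p)\le L_{(p-c)^+}(p)$ and $\rho(r)\le r+c$,
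\begin{equation}\label{eq:g}
g(p)\ge py+\varphi(p),\quad\text{with equality if $\rho(r)=r+c$ for all $r<p-c$}.
\end{equation}
In particular, equality holds for $p\le P$. Note also that $d(\tau)=\tau-c+g(1-\tau)$.

\subsection{Proof of Lemma~\ref{lem:normal}}\label{sec:normal}

\paragraph{Part (a).}
Let $a=P-c\ge0.195$. The line $\ell_a$ touches $d$ at $0.41$, and $S(a)\ge-\ln P$. For $\theta\in[P,1]$,
\[
\ell_a(\theta)-(\theta-c)=(1-\theta)(1-S(a))-a\le0.41\,(1+\ln0.59)-0.195<0 .
\]
On $[0.41,1]$, the left tangent of $d$ at $\tau\in(0,0.41]$ lies below $\ell_a$. Hence $r>d(\tau)+s(r+c-\tau)$ for all $r\ge a$, and the bound of Lemma~\ref{lem:excess} vanishes. The case $\tau=0$ is trivial.

\paragraph{Part (b): A Family of Linear Inequalities.}
For small $\tau$ we have $\tau\ge W(\tau)\ge F(\tau)=\tau S(0)$, so $y\ge0$. Take $0\le b<\tau\le0.41$, $\theta\in(\tau,P]$ and $\beta\in(b,P]$, and put $Q=(\tau-b)/(\theta-b)$. We claim that
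\begin{equation}\label{eq:linear}
\Big(1-\frac b\beta\Big)\Big[\big(d(\tau)-d(b)\big)\ln\frac1Q+(1-Q)\,d(b)\Big]\le\tau y+Q\varphi(\theta)+(1-Q)\frac b\beta\varphi(\beta).
\end{equation}

Let $Z\ge\tau$ be a random variable with $\Pr[Z\ge z]=(\tau-b)/(z-b)$. Let $\lambda$ be the affine function that agrees with $d$ at $b$ and $\tau$. Set $\chi_r=1$ if $\lambda(Z)\ge r$ or $Z\ge\rho(r)$, and $\chi_r=b/\rho(r)$ otherwise. These two events are nested. So when $U_r(\tau)$ is given by~\eqref{eq:U}, $\E\chi_r$ is the larger of the terms indexed by $b$ and by $\tau$. In all cases $\E\chi_r\le U_r(\tau)$.

Given $Z\ge\theta$, the mean of $\int_0^\Gamma\chi_r\dr$ is at least $F(\theta)$. Given $Z=z<\theta$, the integral is at least $F_{\lambda(z)}(b)$, which by concavity is at least $(1-b/\beta)\lambda(z)+(b/\beta)F(\beta)$. Therefore
\[
\tau\ge W(\tau)\ge QF(\theta)+\Big(1-\frac b\beta\Big)\E\big[\lambda(Z)\one_{Z<\theta}\big]+(1-Q)\frac b\beta F(\beta).
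\]
The expectation equals the square bracket in~\eqref{eq:linear}. Substituting $\tau=Q\theta+(1-Q)b$ and~\eqref{eq:g} proves the claim.

The function $\varphi$ decreases with $c$. For $c\ge0.393$, its values at $0.41$, $0.42$, $0.44$, $0.45$, $0.48$ are at most $0.000363$, $0.000907$, $0.002705$, $0.003948$, $0.008989$, respectively. Since $\ln(1/Q)\ge1-Q$, inequality~\eqref{eq:linear} turns an upper bound on $d(b)$ into an upper bound on $d(\tau)$. Starting from $d(0)=0$, we obtain:
\begin{center}
\begin{tabular}{cccc|l}
$b$&$\tau$&$\theta$&$\beta$&upper bound on $d(\tau)$\\\hline
$0$&$0.17$&$0.41$&any&$0.1932\,y+0.00018$\\
$0.17$&$0.25$&$0.44$&$0.42$&$0.4268\,y+0.00155$\\
$0.25$&$0.30$&$0.48$&$0.44$&$0.6632\,y+0.00556$\\
$0.25$&$0.31$&$0.48$&$0.44$&$0.7263\,y+0.00671$\\
$0.25$&$0.35$&$0.45$&$0.44$&$1.2883\,y+0.00960$
\end{tabular}
\end{center}
In the other direction, \eqref{eq:g} gives
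\[
d(\tau)\ge2\tau-1+(1-\tau)\Big(y+\ln\frac{1-\tau}c\Big)\qquad\text{for }\tau\le0.41 .
\]
Suppose $c=0.393$. Then $d(0.30)\ge0.7y+0.00408$ and $d(0.31)\ge0.69y+0.00838$. The third row gives $y<0.041$, and the fourth gives $y>0.045$. This contradiction shows that $\Gamma<0.607$.

For every $c\le0.395$ we have $d(0.35)\ge0.65y+0.02375$. The last row then gives $y\ge0.022$.

\paragraph{Part (b): Large Initial Prices.}
As $W(1)=\Gamma$, it remains to treat $0.41<\tau<1$. Put $p=1-\tau$, $\gamma=g(p)$ and $x=g'(p)=y+(\ln(p/c))^+$. Then $0<x<1$, $d(\tau)=\tau-c+\gamma$ and $d'(\tau)=1-x$. As a function of $r+c-\tau$, the bracket in Lemma~\ref{lem:excess} is a triangle of height $\gamma$ over $[0,\gamma/x]$. Hence
\[
W(\tau)-F(\tau)\le\frac{\gamma^2}{2x\tau},
\]
and we must show that the right-hand side is at most $g(\tau)$. The function $g$ is convex and non-decreasing, with $g(0)=0$, so $\gamma\le px$. If $\tau\ge1/2$, the right-hand side is therefore at most $g(p)\le g(\tau)$.

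Now let $p\in[0.5,0.59]$. Here $\gamma/p=x-(1-c/p)\le x-0.21<2x^2$. So the derivative of $\gamma^2/x$ with respect to $p$, which is $\gamma\big(2-\gamma/(px^2)\big)$, is positive. Since $g(\tau)\ge0.41y$, it suffices to check $p=0.59$. There $\gamma\le0.59y+0.0428$ and $x\ge y+0.401$, so we need
\[
(0.59y+0.0428)^2\le2\cdot0.41^2\,y\,(y+0.401).
\]
The left side minus the right side is convex in $y$, and is negative at $y=0.022$ and at $y=1$. This finishes the proof. \qed

\subsection{A Feasible Profile for $\Gamma=0.605$}\label{sec:example}

Let $c=0.395$. Set $\rho(r)=r+c$ for $r<0.295$. Let $\rho$ take the values $0.69$, $0.72$, $0.75$, $0.81$, $0.92$ on the consecutive intervals whose left endpoints are $0.295$, $0.3276$, $0.3852$, $0.4677$, $0.5406$. This is a normal profile, with $y=0.044948\ldots$ By Lemma~\ref{lem:normal}(b), it suffices to show $W(\tau)\le\tau$ for $\tau\le0.41$.

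The function $d$ vanishes on $[0,b_1]$ and equals $s_jq-w_j$ on $[b_j,b_{j+1}]$ for $j\le4$, with the values below. The last row describes its right tangent at $b_5$. The number $T_j$ solves $s_j(T_j+c)-w_j=T_j$, and $T_0=0$. Non-terminating entries are rounded.
\begin{center}
\begin{tabular}{c|ccccc}
$j$&$b_j$&$d(b_j)$&$s_j$&$w_j$&$T_j$\\\hline
1&0.08&0&0.07&0.0056&0.023710\\
2&0.19&0.0077&0.16&0.0227&0.048214\\
3&0.25&0.0173&0.27&0.0502&0.077329\\
4&0.28&0.0254&0.35&0.0726&0.101\\
5&0.31&0.0359&0.397246&0.087246&0.115579
\end{tabular}
\end{center}
For $\tau\le b_1$ we have $W(\tau)=F(\tau)\le\tau$. For larger $\tau$, let $s$ be the left derivative of $d$ at $\tau$, and let $T=T(\tau)$ solve $d(\tau)+s(T+c-\tau)=T$. By the proof of Lemma~\ref{lem:normal}(a), $T<P-c$.

For $0<r\le T$, some supporting line of $d$ passes through the point $(r+c,r)$ and touches $d$ in $[0,\tau]$. Its slope $s(r)$ increases with $r$, so $\nu(r)=1/((r+c)s(r))$ is decreasing. If $r>d(\tau)$, the touching point attains the maximum in~\eqref{eq:U}. For $r>T$, Lemma~\ref{lem:excess} gives $U_r(\tau)=\tau/\rho(r)$. Therefore
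\begin{equation}\label{eq:W}
W(\tau)=T-\int_0^T\big(r-d(\tau)\big)^+\nu(r)\dr+\tau S(T),\qquad S(T)=1-y-\ln\Big(1+\frac Tc\Big).
\end{equation}
On $[T_{j-1},T_j]$ the touching point is $b_j$. With $\mu_j=b_j/(c+d(b_j))$, we have there
\[
\nu(r)=\frac{1-\mu_j}{r-d(b_j)}+\frac{\mu_j}{r+c},\qquad r\nu(r)=1-\frac{b_j}{r+c}+d(b_j)\,\nu(r).
\]
So all the integrals below are elementary.

\paragraph{The Linear Pieces.}
Let $\tau\in(b_j,b_{j+1}]$ with $j\le4$. For any $a\in(0,T_j]$, put $n=\int_a^{T_j}\nu(r)\dr$ and $m=\int_a^{T_j}r\nu(r)\dr$. Using $(r-d(\tau))^+\ge(r-d(\tau))\one_{r>a}$ in~\eqref{eq:W} gives
\[
W(\tau)-\tau\le(T_j-m-nw_j)+\tau\Big(ns_j-y-\ln\Big(1+\frac{T_j}c\Big)\Big).
\]
The following choices make this bound negative on each piece.
\begin{center}
\begin{tabular}{c|ccc|r}
$j$&$a$&$n$&$m$&upper bound on $W(\tau)-\tau$\\\hline
1&0.004&1.42893&0.015852&$-0.0001-0.0030\,\tau$\\
2&0.013&1.00171&0.026318&$-0.0008+0.0002\,\tau$\\
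3&$T_1$&0.81704&0.036077&$0.0003-0.0030\,\tau$\\
4&0.031&0.76869&0.044469&$0.0008-0.0035\,\tau$
\end{tabular}
\end{center}

\paragraph{The Smooth Piece.}
Let $\tau\in(0.31,0.41]$, $p=1-\tau$ and $x=y+\ln(p/c)$. By~\eqref{eq:g}, $s=1-x$, $d''(\tau)=1/p$ and $g(p)=px-p+c$. Also $T-d(\tau)=s\,g(p)/x$. When we differentiate~\eqref{eq:W}, the terms containing $T'$ cancel, because $s\nu(T)=1/(T+c)$. This gives
\begin{align*}
W'(\tau)&=s\int_{d(\tau)}^T\nu(r)\dr+S(T),\\
W''(\tau)&=\frac1p\int_{d(\tau)}^T\nu(r)\dr-s^2\nu(d(\tau))\le s\,\nu(d(\tau))\,\frac{c-p(1-x^2)}{px}.
\end{align*}
On this piece $x>0.44$, so $p(1-x^2)$ decreases in $p$. At $p=0.69$ it exceeds $0.43>c$. Thus $W$ is concave on the piece. It is continuous at $0.31$, where $W(0.31)\le0.31$ by the last table. Since $\int_{0.0359}^{T_5}\nu(r)\dr<0.7401$ and $S(T_5)<0.6985$, its right derivative at $0.31$ is less than $0.993$. Hence $W(\tau)\le\tau$ on $[0.31,0.41]$, and the profile is feasible. \qed

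\end{document}
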